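# The sharp Sobolev threshold for three-dimensional compressible Euler flow with rough vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the barotropic compressible Euler equations on $\mathbb R^3$, with velocity and density in $H^s$, $s>2$, and vorticity in $H^\sigma$, $3/2<\sigma\le s$. We prove local well-posedness when $(s-\frac32)(\sigma+2)>2$. When $(s-\frac32)(\sigma+2)<2$ and the pressure law is genuinely nonlinear, we construct arbitrarily small data that have no $H^s$ solution on any time interval. In particular, Q. Wang's conjecture, which is the case $\sigma=s-\frac12$, is true for $s>\sqrt{17}/2$ and false for $2<s<\sqrt{17}/2$.

## 1. Introduction

Let the pressure $p(\rho)$ be smooth with $p'>0$, and fix $\bar\rho>0$. Put $c=\sqrt{p'}$, $\varrho=\log(\rho/\bar\rho)$ and $h=\int_0^\varrho c\,d\varrho$. The variable $h$ ranges over an open interval $J\ni0$, and we regard $c$ as a function of $h$. For $U=(h,v)$ the Euler equations are the symmetric system
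$$
\mathcal L_UU=0,\qquad \mathcal L_U=\mathbf T+c(h)S(\nabla),\qquad \mathbf T=\partial_t+v\cdot\nabla, \tag{1.1}
$$
where $S(\xi)(Z^0,\mathbf Z)=(\xi\cdot\mathbf Z,\,Z^0\xi)$. Write $\omega=\operatorname{curl}v$ and
$$
\|U\|_{\mathcal H^{s,\sigma}}=\|U\|_{H^s}+\|\omega\|_{H^\sigma}.
$$
For $s>2$, an *$H^s$ solution* is a solution $U\in L^\infty([0,T];H^s)$ with $h$ in a compact subset of $J$. Such a solution is continuous in $H^2$ and weakly continuous in $H^s$.

### Previous results

The classical theory [M] requires $s>5/2$. For irrotational flow, $s>2$ suffices by Smith–Tataru [ST2], and this is sharp [L, ACY]. For incompressible flow, $\sigma>3/2$ is sharp by Bourgain–Li [BL].

Wang [W] proved local existence and uniqueness for $2<\sigma<s$. Disconzi–Luo–Mazzone–Speck [DLMS] independently obtained a related result, allowing entropy, under an additional Hölder condition. The best results known to me are those of Andersson–Zhang [AZ], who proved well-posedness in the two cases
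$$
s>2,\ \sigma=2\qquad\text{and}\qquad s=\tfrac52,\ \sigma>\tfrac32 .
$$
See [Z] for a recent account. None of these results covers a pair with $s<5/2$ and $\sigma<2$.

Wang conjectured well-posedness for all $s>2$ with $\sigma=s-\frac12$. The abstract of the published version of [W] states the conjecture for all $s>2$ and $\sigma>3/2$.

### New results

Let
$$
s_*(\sigma)=\frac32+\frac2{\sigma+2}=2+\frac{2-\sigma}{2(\sigma+2)} .
$$

**Theorem 1 (well-posedness).** *Let $s>2$, $3/2<\sigma\le s$ and $s>s_*(\sigma)$. For every $M$ and every compact interval $K\subset J$ there are $T,C>0$ with the following property. If $\|U_0\|_{\mathcal H^{s,\sigma}}\le M$ and $h_0$ takes values in $K$, then (1.1) has a solution $U\in C([0,T];\mathcal H^{s,\sigma})$ with $U(0)=U_0$ and*
$$
\|U\|_{L^\infty\mathcal H^{s,\sigma}}+\|\nabla U\|_{L^2L^\infty}\le C .
$$
*It is unique among $H^s$ solutions. On this set of data, the map $U_0\mapsto U$ is continuous from $\mathcal H^{s,\sigma}$ to $C([0,T];\mathcal H^{s,\sigma})$.*

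**Theorem 2 (non-existence).** *Assume $2p'(\bar\rho)+\bar\rho p''(\bar\rho)\neq0$, as holds for $p=\rho^\gamma$ with $\gamma>0$. Let $\sigma\ge3/2$ and $2<s<s_*(\sigma)$. There are compactly supported data, smooth away from one point and arbitrarily small in $\mathcal H^{s,\sigma}$, that have no $H^s$ solution on any interval $[0,T]$, $T>0$.*

**Corollary.** *For such pressure laws:*

1. *With $\sigma=s-\frac12$, the problem is well-posed for $s>\sqrt{17}/2=2.0615\ldots$ and ill-posed for $2<s<\sqrt{17}/2$.*
2. *For $s>2$, it is well-posed for every $\sigma\in(3/2,s]$ if and only if $s\ge 29/14$.*
3. *The exponent $\sigma=2$ of [AZ] is the least one that works for every $s>2$.*

The borderline $s=s_*(\sigma)$ is left open. The only deep result used is Wang's theorem, quoted in Section 2.

### Method

The following picture explains the exponent. A jet of width $r$ and unit length can trap sound of wavelength $\varepsilon$ if its speed is about $(\varepsilon/r)^2$. Its vorticity then has $H^\sigma$ norm about $\varepsilon^2r^{-2-\sigma}$. A trapped pulse with gradient of size one has $H^s$ norm about $\varepsilon^{3/2-s}r$. Both norms can be small exactly when $s<s_*(\sigma)$.

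Waveguides were used against linear Strichartz estimates in [SS, ST1]. To obtain a nonlinear effect we modulate the jet periodically along its axis, in the spirit of quasi-phase-matching in optics [ABDP]. The modulation is chosen so that the pulse follows Burgers' equation.

For Theorem 1 we cover spacetime by small cylinders. On each we compare the solution with a smoother one, to which Wang's theorem applies after rescaling. Frequency-dependent localization and rescaling of this kind appear in [T, AIT, AZ]. The sharp exponent comes from two further facts: the rough part of the vorticity is carried along particle paths, and sound crosses those paths transversally.

## 2. Notation and quoted results

In any dimension, $\chi$ denotes a smooth radial function with $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. The frequencies $\lambda,\mu,\nu$ are dyadic. Let $P_{\le\nu}=\chi(D/\nu)$ for $\nu\geq1$ and $P_{\le\nu}=0$ for $\nu<1$. Put
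$$
P_\nu=P_{\le\nu}-P_{\le\nu/2},\qquad P_{>\nu}=1-P_{\le\nu},\qquad \tilde P_\nu=\chi(D/4\nu)-\chi(8D/\nu).
$$
The matrix $S(\xi/|\xi|)$ has eigenvalues $\pm1$ and $0$. Let $\Pi_\pm$ be the Fourier multipliers given by the eigenprojections for $\pm1$, and let $\Pi=\Pi_++\Pi_-$. Thus
$$
\Pi Z=(Z^0,\nabla\Delta^{-1}\operatorname{div}\mathbf Z),\qquad S(\nabla)(1-\Pi)=0 .
$$

For $m\in C_c^\infty$ and $1\le p\le\infty$, the kernel representation and an integration by parts give
$$
\lambda\|[m(D/\lambda),a]f\|_p+\|[m(D/\lambda),a]\nabla f\|_p\lesssim\|\nabla a\|_\infty\|f\|_p. \tag{2.1}
$$
For $Z\in C^1(I;H^\infty)$ define
$$
\|Z\|_{X_U(I)}=\|Z\|_{L^\infty(I;L^2)}+\|\mathcal L_UZ\|_{L^1(I;L^2)} .
$$
Suppose $\|\nabla U\|_{L^1(I;L^\infty)}\lesssim1$. The energy inequality gives
$$
\|Z\|_{X_U(I)}\lesssim\inf_{t\in I}\|Z(t)\|_2+\|\mathcal L_UZ\|_{L^1(I;L^2)} . \tag{2.2}
$$
If $m\in C_c^\infty$ is scalar, or is a matrix commuting with $S(\xi)$, then (2.1) gives
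$$
\|m(D/\lambda)Z\|_{X_U(I)}\lesssim\|Z\|_{X_U(I)} . \tag{2.3}
$$

The wave operator of the acoustic metric of a solution $U$ has the form
$$
\Box_g\psi=-\mathbf T^2\psi+c^2\Delta\psi+O(|\nabla U|)\cdot(\mathbf T\psi,\nabla\psi).
$$

**Theorem W (Wang).** *Let $0<\kappa<1/2$ and $M>0$, and let $\mathcal K\subset J\times\mathbb R^3$ be compact. There are $T_0,C>0$ with the following property. Suppose $U_0$ takes values in $\mathcal K$, $U_0-\bar U\in C_c^\infty$ for a constant $\bar U$, and $\|U_0-\bar U\|_{\mathcal H^{2+\kappa,2+\kappa}}\le M$. Then the smooth solution exists on $[0,T_0]$, stays in a fixed compact subset of $J\times\mathbb R^3$, and satisfies*
$$
\|\nabla U\|_{L^2L^\infty}+\|\nabla U\|_{L^\infty H^1}\le C .
$$
*Moreover, solutions of $\Box_g\psi=0$ on $[0,T_0]$ satisfy*
$$
\|P_\nu(\mathbf T\psi,\nabla\psi)\|_{L^2L^\infty}\le C\nu^{1+\kappa}\|(\mathbf T\psi,\nabla\psi)(0)\|_2. \tag{2.4}
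$$

This is [W, Theorems 1.1 and 4.3] (arXiv numbering) with $s=2+\kappa$. Theorem 4.3 there gives an $L^qL^\infty$ bound with factor $\nu^{3/2-1/q}$ on each of $O(\nu^{8\epsilon_0})$ subintervals, where $\epsilon_0<\kappa/5$ and $q>2$ is close to $2$. Square summation gives (2.4); bounded $\nu$ is covered by Bernstein's inequality. A second proof of such estimates is given in [AZ].

**Lemma 2.1.** *In the setting of Theorem W, for $\nu\ge2$ and any interval $I\subset[0,T_0]$,*
$$
\|P_\nu\Pi Z\|_{L^2(I;L^\infty)}\lesssim\nu^{1+\kappa}\|Z\|_{X_U(I)}.
$$

*Proof.* By (2.3) we may replace $Z$ by $\tilde P_\nu\Pi Z$. In the variables $(Z^0,\mathbf Z)=(-c^{-1}\mathbf T\psi,\nabla\psi)\in\Pi L^2$, the equation $\Box_g\psi=0$ reads $\mathcal L^\sharp Z=0$, where
$$
\mathcal L^\sharp Z=\big(\mathbf TZ^0+c\operatorname{div}\mathbf Z+O(|\nabla U|)Z,\ \ \partial_t\mathbf Z+\nabla(v\cdot\mathbf Z+cZ^0)\big).
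$$
If $Z=\Pi Z$, then $\mathcal L^\sharp Z\in\Pi L^2$ and $|\mathcal L^\sharp Z-\mathcal L_UZ|\lesssim|\nabla U||Z|$. By the energy inequality, (2.4) holds with data at any time. Duhamel's formula therefore gives the desired bound for $P_\nu(cZ^0,\mathbf Z)$. Finally, (2.1) and Bernstein's inequality give $\|[P_\nu,c]Z^0\|_\infty\lesssim\nu^{1/2}\|\nabla U\|_\infty\|Z\|_2$. ∎

The next lemma is the relative energy estimate of Dafermos and DiPerna; see [D]. It needs no Lipschitz bound on $U$.

**Lemma 2.2.** *Let $U$ be an $H^s$ solution on $[0,t]$, and let $\hat U\in L^\infty H^2$ with $\partial_t\hat U\in L^\infty H^1$. Suppose both take values in a compact set $\mathcal K\subset J\times\mathbb R^3$. There is $C_0=C_0(\mathcal K)$ such that, for $0<r\le\infty$,*
$$
\|(U-\hat U)(t)\|_{L^2(B(0,r))}\le C_0e^{C_0\|\nabla\hat U\|_{L^1L^\infty}}\Big(\|(U-\hat U)(0)\|_{L^2(B(0,r+C_0t))}+\|\mathcal L_{\hat U}\hat U\|_{L^1L^2}\Big).
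$$

*Proof.* In the variables $\mathsf u=(\rho,\rho v)$ we have $\partial_t\mathsf u+\partial_jf^j(\mathsf u)=0$ and $\partial_t\hat{\mathsf u}+\partial_jf^j(\hat{\mathsf u})=\mathsf R$, with $|\mathsf R|\lesssim|\mathcal L_{\hat U}\hat U|$. Let $\mathcal E$ be the strictly convex energy and $\mathcal F^j$ its flux. Put
$$
\mathsf e=\mathcal E(\mathsf u)-\mathcal E(\hat{\mathsf u})-D\mathcal E(\hat{\mathsf u})(\mathsf u-\hat{\mathsf u}),\qquad
\mathsf q^j=\mathcal F^j(\mathsf u)-\mathcal F^j(\hat{\mathsf u})-D\mathcal E(\hat{\mathsf u})\big(f^j(\mathsf u)-f^j(\hat{\mathsf u})\big).
$$
Then $\mathsf e\approx|U-\hat U|^2$ and $|\mathsf q|\le C\mathsf e$. Since $D^2\mathcal E\,Df^j$ is symmetric,
$$
\partial_t\mathsf e+\partial_j\mathsf q^j=-D^2\mathcal E(\hat{\mathsf u})\big[\partial_j\hat{\mathsf u},\,f^j(\mathsf u)-f^j(\hat{\mathsf u})-Df^j(\hat{\mathsf u})(\mathsf u-\hat{\mathsf u})\big]-D^2\mathcal E(\hat{\mathsf u})[\mathsf R,\mathsf u-\hat{\mathsf u}].
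$$
The right side is $O(|\nabla\hat U|\mathsf e+|\mathsf R|\mathsf e^{1/2})$. Integrate over balls shrinking at speed $C$ and apply Gronwall's inequality. ∎

## 3. Energy estimates and transport of the vorticity

Until the proof of Theorem 1, $U$ is an $H^\infty$ solution on $[0,T]$, $T\le1$, such that
$$
\|U(0)\|_{\mathcal H^{s,\sigma}}\le M,\qquad h(t,x)\in K',\qquad \|\nabla U\|_{L^2L^\infty}\le1. \tag{A}
$$
Here $s>2$, $3/2<\sigma\le s$, and $K'\subset J$ is a compact interval. Implicit constants depend on $M$, $K'$ and the exponents, but not on $T$. We write $\mathcal L=\mathcal L_U$, $X=X_U$ and $c_*=\min_{K'}c$.

The vorticity satisfies
$$
\partial_t\omega+\operatorname{curl}(\omega\times v)=0,\qquad\text{that is,}\qquad\mathbf T\omega=\omega\cdot\nabla v-\omega\operatorname{div}v .
$$
Integration along particle paths gives $|U|+|\omega|\lesssim1$. The flow $\Phi_t$ of $v$ and its inverse have Lipschitz constant at most $e$.

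Call a sequence $\beta$ *admissible* if $\beta_1=1$ and $1\le\beta_{2\nu}/\beta_\nu\le\sqrt2$. Set $\|f\|_{a,\beta}^2=\sum_\nu\beta_\nu^2\nu^{2a}\|P_\nu f\|_2^2$. These weights are needed only for the continuity statements.

**Proposition 3.1.** *Under (A), for every admissible $\beta$,*
$$
\|U(t)\|_{s,\beta}+\|\omega(t)\|_{\sigma,\beta}\lesssim\|U(0)\|_{s,\beta}+\|\omega(0)\|_{\sigma,\beta},\qquad \|\tilde P_\nu U\|_{X}\lesssim\nu^{-s}. \tag{3.1}
$$
*Moreover, $\omega=\omega^\sharp+\sum_{\nu\ge2}\operatorname{curl}\eta_\nu$, where $\|\omega^\sharp\|_{L^\infty H^s}\lesssim1$ and $\eta_\nu$ has frequencies in $\nu/2\le|\xi|\le2\nu$. There is a function $G$, independent of time, with $\|G\|_2\lesssim1$ and*
$$
|\nabla^k\eta_\nu(t,\Phi_t(a))|\le\nu^{k-1-\sigma}G(a),\qquad0\le k\le4. \tag{3.2}
$$

*Proof.* Let $e_\nu=\sum_{\nu'}\min(1,\nu'/\nu)^{s+1}\|P_{\nu'}U\|_2$. Schur's test gives $\|\beta_\nu\nu^se_\nu\|_{\ell^2}\lesssim\|U\|_{s,\beta}$.

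Let $a$ and $f$ be smooth functions of $U$ vanishing at $U=0$. Telescoping gives $f=\sum m_{\nu'}P_{\nu'}U$ with $\|\nabla^km_{\nu'}\|_\infty\lesssim_k\nu'^k$. Hence $\|P_{>\nu/32}f\|_2\lesssim e_\nu$, and likewise for $a$. If $Q_\nu$ is $P_\nu$, or is $m(D/\nu)$ with $m$ smooth and supported in $1/8\le|\xi|\le8$, then
$$
\|[Q_\nu,a]\nabla f\|_2\lesssim\|\nabla U\|_\infty e_\nu. \tag{3.3}
$$
Indeed, (2.1) handles $P_{>\nu/32}f$, and the remaining term equals $Q_\nu(P_{>\nu/32}a\,\nabla P_{\le\nu/32}f)$.

Thus $\|\mathcal LP_\nu U\|_2+\|\mathcal L\tilde P_\nu U\|_2\lesssim\|\nabla U\|_\infty e_\nu$. The bounds on $U$ in (3.1) follow from (2.2) and Gronwall's inequality.

For the vorticity we use a normal form based on $\operatorname{div}v=-\mathbf T\varrho$. The same identity underlies the integration by parts in [W, Section 3]. Fix $\nu$, and put $\omega^{lo}=P_{\le\nu/16}\omega$ and $\omega^{hi}=\omega-\omega^{lo}$. By (2.1),
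$$
\mathbf TP_\nu\omega=-P_\nu\operatorname{curl}(\omega^{lo}\times\tilde P_\nu v)+O_{L^2}(\|\nabla U\|_\infty\|\omega^{hi}\|_2),\qquad \|\mathbf T\omega^{lo}\|_\infty\lesssim\|\nabla U\|_\infty .
$$
Let $Y=-\nabla\Delta^{-1}\tilde P_\nu\varrho$. The Hodge decomposition of $\tilde P_\nu v$ and (3.3) give
$$
\nu\|Y\|_2\lesssim e_\nu,\qquad\nu\|\tilde P_\nu v-\mathbf TY\|_2\lesssim\|\omega^{hi}\|_2+\|\nabla U\|_\infty e_\nu .
$$
Define $W_\nu=P_\nu\omega+P_\nu\operatorname{curl}(\omega^{lo}\times Y)$. Up to the $O_{L^2}$ term above, $\mathbf TW_\nu$ equals
$$
P_\nu\operatorname{curl}\big(\omega^{lo}\times(\mathbf TY-\tilde P_\nu v)+\mathbf T\omega^{lo}\times Y\big)+[\mathbf T,P_\nu\operatorname{curl}](\omega^{lo}\times Y).
$$
Since $\|\omega^{lo}\|_\infty\lesssim1$, we obtain
$$
\|W_\nu-P_\nu\omega\|_2\lesssim e_\nu,\qquad \|\mathbf TW_\nu\|_2\lesssim(1+\|\nabla U\|_\infty)\big(e_\nu+\|P_{>\nu/16}\omega\|_2\big). \tag{3.4}
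$$
As $0<\sigma\le s$, the $L^2$ transport estimate and Gronwall's inequality give the bound on $\omega$ in (3.1).

The field $W_\nu$ is divergence free. For $\nu\ge2$ put $\eta_\nu=\operatorname{curl}(-\Delta)^{-1}W_\nu$, so that $\operatorname{curl}\eta_\nu=W_\nu$. The first bound in (3.4) controls $\omega^\sharp$ in $H^s$. Let
$$
g_\nu(a)=\sup_t\sum_{k\le4}\nu^{1+\sigma-k}|\nabla^k\eta_\nu(t,\Phi_t(a))| .
$$
Integrating along particle paths and using (2.1), we get
$$
\|g_\nu\|_2\lesssim\nu^\sigma\big(\|W_\nu(0)\|_2+\|\mathbf TW_\nu\|_{L^1L^2}\big).
$$
The right side is bounded in $\ell^2_\nu$ by (3.4) and Minkowski's inequality. Take $G=(\sum g_\nu^2)^{1/2}$. ∎

## 4. A local energy estimate

Call a $C^1$ curve $\gamma:I\to\mathbb R^3$ *slow* if $|\dot\gamma-v(t,\gamma)|\le c_*/4$. Define
$$
\|f\|_{LE(I)}^2=\|f\|^2_{L^\infty(I;L^2)}+\sup_{\gamma\text{ slow},\ r>0}\ \frac1r\int_I\int_{B(\gamma(t),r)}|f|^2\,dx\,dt .
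$$

**Lemma 4.1.** *Assume (A). For scalar $m\in C_c^\infty(\mathbb R^3\setminus\{0\})$, $\lambda\ge1$ and $I\subset[0,T]$,*
$$
\|m(D/\lambda)\Pi Z\|_{LE(I)}\lesssim_m\|Z\|_{X(I)} .
$$

*Proof.* Translate $x$ by $\gamma(t)$. This replaces $v$ by $v-\dot\gamma$ and $\gamma$ by $0$. Since $H^2\subset C^{1/2}$, there is $r_0\approx1$ such that $|v|\le c_*/2$ on $B(0,4r_0)$. Only radii $r\le r_0/2$ need to be considered.

Put $Z_1=\chi(x/r_0)Z$. By decay of the kernel, $|m(D/\lambda)\Pi(Z-Z_1)|\lesssim\|Z(t)\|_2$ on $B(0,r_0/2)$, which is acceptable. Replacing $v$ by $\chi(x/2r_0)v$ does not change $\mathcal LZ_1$. We may therefore assume $Z=Z_1$ and $|v|\le c_*/2$ everywhere.

Split $m$ into finitely many pieces $m_i$ supported in balls $B(\xi_i,d)$, with $d$ small and $\xi_i\in\operatorname{supp}m$. Let $Z'=m_i(D/\lambda)\Pi_\pm Z$ and $\theta=\xi_i/|\xi_i|$. Then $(S(\theta)\mp1)Z'=k*Z'$, where the kernel $k$ has symbol
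$$
\big(S(\theta)-S(\xi/|\xi|)\big)\,\chi\big((\xi/\lambda-\xi_i)/d\big).
$$
Rescaling this symbol shows that $\|k\|_1\le Cd$.

Let $F(b)=\int_I\int_{x\cdot\theta=b}|Z'|^2$ and $F^*=\sup_bF(b)<\infty$. The energy identity in the half-space $x\cdot\theta>b$, together with (2.3), gives
$$
\Big|\int_I\int_{x\cdot\theta=b}(v\cdot\theta)|Z'|^2+c\,\langle S(\theta)Z',Z'\rangle\Big|\le C_d\|Z\|_X^2 .
$$
By Minkowski's inequality, $k*Z'$ has $L^2$ norm at most $Cd\sqrt{F^*}$ on $I\times\{x\cdot\theta=b\}$. So the left side is at least $\frac12c_*F(b)-CdF^*$. For small $d$ this yields $F^*\lesssim\|Z\|_X^2$. Integrate over $|b|\le r$. ∎

## 5. The Strichartz estimate on a small cylinder

Assume now that $3/2<\sigma<2$. Fix $0<\delta<(2-\sigma)/100$ and put $\kappa=\min(\delta/32,s-2)$. The frequency $\lambda$ is large, depending only on the constants in (A) and on the exponents.

**Proposition 5.1.** *Let $R$ be a power of $2$ with $\lambda^{-1/2}\le R\le\lambda^{-\delta}$, and let $\ell=\lambda^{-\delta}R$. Let $I=[t_0,t_1]\subset[0,T]$ have length at most $\ell$. Suppose*
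$$
\mathfrak m:=\int_{B(x_0,2R)}G(\Phi_{t_0}^{-1}x)^2\,dx\quad\text{satisfies}\quad R^{\sigma+1}\mathfrak m\lesssim\lambda^{\sigma-2-\delta}. \tag{5.1}
$$
*Then*
$$
\|P_\lambda\Pi Z\|_{L^2(I;L^\infty(B(x_0,\ell)))}\lesssim\lambda^{1+\kappa}\|Z\|_{X(I)} .
$$

*Proof.* All time norms are over $I$. Choose a dyadic $\mu\approx(\lambda/R)^{1/2}$. Then $\mu\ell\ge1$, and (5.1) becomes
$$
R^{3/2}\mu^{2-\sigma}\mathfrak m^{1/2}\lesssim\lambda^{-\delta/2}. \tag{5.2}
$$

**Step 1. A comparison solution.** Put
$$
\eta^>=\sum_{\nu>\mu}\eta_\nu(t_0),\qquad U'=U(t_0)-(0,\eta^>),\qquad\bar U=U'(x_0).
$$
The function $U'$ is smooth. By (3.2), $\|U'\|_{H^{2+\kappa}}\lesssim1$ and $\|\eta^>\|_\infty\lesssim\mu^{-1}$. Let $\tilde U$ solve (1.1) with
$$
\tilde U(t_0)=\bar U+\chi\big((x-x_0)/R\big)(U'-\bar U).
$$
We check the hypothesis of Theorem W after the rescaling $f^R(y)=f(x_0+Ry)$. Splitting $f$ at frequency $1/R$ shows that, for fixed $\chi'\in C_c^\infty$,
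$$
\|\chi'(f^R-f(x_0))\|_{H^{2+\kappa}}\lesssim R^{1/2}\|f\|_{H^{2+\kappa}} .
$$
This bounds the rescaled datum minus $\bar U$ in $H^{2+\kappa}$. It also bounds the first two terms of the rescaled vorticity, which is
$$
\nabla\chi\times\big((v')^R-\bar v\big)+\chi R(\omega^\sharp)^R+\sum_{2\le\nu\le\mu}\chi R(\operatorname{curl}\eta_\nu)^R .
$$
For $\nu\le1/R$, the summand has $H^3$ norm $\lesssim R\nu^{3/2-\sigma}$ by Bernstein's inequality. For $1/R<\nu\le\mu$, its $H^{2+\kappa}$ norm is $\lesssim R^{-1/2}\mathfrak m^{1/2}\nu^{-\sigma}(\nu R)^{2+\kappa}$ by (3.2) and interpolation. By (5.2), the whole sum is $\lesssim1+\lambda^{-\delta/2}(\mu R)^\kappa\lesssim1$.

Thus $\tilde U$ exists on $[t_0,t_0+T_0R]\supset I$. Write $\tilde{\mathcal L}$, $\tilde{\mathbf T}$, $\tilde X$ for the objects attached to $\tilde U$. Scaling back Theorem W and Lemma 2.1 gives
$$
\|\nabla\tilde U\|_{L^2L^\infty}+\|\nabla^2\tilde U\|_{L^\infty L^2}+\|\nabla\tilde U\|_{L^\infty L^6}\lesssim R^{-1/2}, \tag{5.3}
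$$
$$
\|P_\nu\Pi Z\|_{L^2L^\infty}\lesssim\nu^{1+\kappa}\|Z\|_{\tilde X}\qquad(\nu>1/R). \tag{5.4}
$$
In particular, the spacetime gradients of $U$ and $\tilde U$ are $O(\lambda^{-\delta/2})$ in $L^1L^\infty$. At time $t_0$ both solutions equal $\bar U+O(R^{1/2})$ on $B(x_0,3R)$. Consequently:

> Every particle path of $\tilde v$ that meets $B(x_0,2R)$ during $I$ stays in $B(x_0,3R)$ and is slow.

**Step 2. A product estimate.** Define
$$
\zeta(x)=\exp\big(-\langle(x-x_0)/\ell\rangle\big),\qquad E=\zeta(U-\tilde U),\qquad\mathbf E=(\nabla E,\ell^{-1}E).
$$
For $k\ge1$ we have $|\nabla^k\log\zeta|\lesssim\ell^{-k}$. Outside $B(x_0,R)$, the $L^2$ and $L^\infty$ norms of $\zeta$ are smaller than any power of $1/\lambda$. We claim that
$$
\big\||E||f|\big\|_{L^2L^2}\lesssim\big(\lambda^{\delta/4}\|\mathbf E\|_{\tilde X}+\lambda^{-3}\big)\|f\|_{LE}. \tag{5.5}
$$
It suffices to estimate the product on $I\times B(x_0,R)$.

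By (5.3), $\|\nabla^2E\|_2\lesssim\ell^{-1/2}\le\lambda$. Bernstein's inequality then disposes of the extreme frequencies:
$$
\|P_{>\lambda^8}E\|_{L^\infty L^\infty}\lesssim\lambda^{-3},\qquad\|P_{\le1/R}E\|_{L^2L^\infty}\lesssim(\ell/R)^{1/2}\|\nabla E\|_{L^\infty L^2}.
$$
Let $1/R<\nu\le\lambda^8$. By (2.3), $\|\tilde P_\nu E\|_{\tilde X}\lesssim\nu^{-1}\|\mathbf E\|_{\tilde X}$. So (5.4) gives
$$
\|P_\nu\Pi E\|_{L^2L^\infty}\lesssim\nu^\kappa\|\mathbf E\|_{\tilde X}.
$$

It remains to treat $V=P_\nu(1-\Pi)E$. Since $S(\nabla)V=0$, we have $\tilde{\mathbf T}\nabla^kV=\tilde{\mathcal L}\nabla^kV$. Let $\gamma_a$ be the particle path of $\tilde v$ with $\gamma_a(t_0)=a$. Integration along these paths and (2.3) show that
$$
H(a):=\sup_{t\in I}\sum_{k\le2}\nu^{-k}|\nabla^kV(t,\gamma_a(t))|\quad\text{satisfies}\quad\|H\|_2\lesssim\nu^{-1}\|\mathbf E\|_{\tilde X}.
$$
The balls $B(\gamma_a(t),1/\nu)$, $a\in(3\nu)^{-1}\mathbb Z^3$, cover $\mathbb R^3$. On each of them, Sobolev's inequality gives $|V|^2\lesssim\nu^3\int_{B(a,3/\nu)}H^2$. If such a ball meets $B(x_0,R)$ at some time, then $\gamma_a$ is slow. Hence
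$$
\int_I\int_{B(x_0,R)}|V|^2|f|^2\lesssim\sum_a\nu^3\Big(\int_{B(a,3/\nu)}H^2\Big)\nu^{-1}\|f\|_{LE}^2\lesssim\|\mathbf E\|_{\tilde X}^2\|f\|_{LE}^2 .
$$
Summation over $\nu$ costs a factor $\lambda^{8\kappa}\le\lambda^{\delta/4}$. This proves (5.5).

**Step 3. The difference is small.** On $B(x_0,R)$ we have $E(t_0)=\zeta\,(0,\eta^>)$. By (3.2), (5.2) and $\mu\ell\ge1$,
$$
\|\mathbf E(t_0)\|_2\lesssim\mathfrak m^{1/2}\mu^{-\sigma}+\lambda^{-3}\lesssim\lambda^{-1-\delta}\ell^{-1/2}.
$$
Write $\mathcal L=\partial_t+A^j(U)\partial_j$. Then
$$
\tilde{\mathcal L}E=(\partial_j\log\zeta)A^j(\tilde U)E+\zeta\big(A^j(\tilde U)-A^j(U)\big)\partial_jU .
$$
The last term is bilinear in $E$ and $\nabla U$, with coefficients smooth in $(U,\tilde U)$. Differentiating once gives
$$
|\tilde{\mathcal L}\mathbf E|\lesssim(\ell^{-1}+|\nabla U|+|\nabla\tilde U|)|\mathbf E|+|E||\nabla U|(|\nabla U|+|\nabla\tilde U|)+|E||\nabla^2U| .
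$$
Since $\|E\|_6\lesssim\|\mathbf E\|_2$, the middle term has $L^2$ norm $\lesssim R^{-1/2}\|\mathbf E\|_2$ by (5.3).

For the last term, write $\nabla^2U=f+f'$ with $f=\sum_{\nu\ge2}\nabla^2P_\nu\Pi U$. Lemma 4.1 and (3.1) give $\|f\|_{LE}\lesssim\sum\nu^{2-s}\lesssim1$. Also $\|f'\|_3\lesssim\|U\|_2+\|\omega\|_{H^{3/2}}\lesssim1$, so $\||E||f'|\|_2\lesssim\|\mathbf E\|_2$.

Since $|I|\le\ell$, the energy inequality, Gronwall's inequality and (5.5) give
$$
\|\mathbf E\|_{\tilde X}\lesssim\lambda^{-1-\delta}\ell^{-1/2}+\ell^{1/2}\big(\lambda^{\delta/4}\|\mathbf E\|_{\tilde X}+\lambda^{-3}\big).
$$
As $\ell^{1/2}\le\lambda^{-\delta}$, we conclude that $\|\mathbf E\|_{\tilde X}\lesssim\lambda^{-1-\delta}\ell^{-1/2}$. Returning to (5.5), we obtain for every $f$
$$
\big\||E||f|\big\|_{L^1L^2}\lesssim\lambda^{-1}\|f\|_{LE}. \tag{5.6}
$$

**Step 4. Conclusion.** Let $Z'=P_\lambda\Pi Z$. Then
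$$
|\tilde{\mathcal L}(\zeta Z')|\lesssim|\mathcal LZ'|+\ell^{-1}|Z'|+|E||\nabla Z'| .
$$
Lemma 4.1 gives $\|\nabla Z'\|_{LE}\lesssim\lambda\|Z\|_X$. Hence $\|\zeta Z'\|_{\tilde X}\lesssim\|Z\|_X$ by (2.3) and (5.6).

Put $Q=(P_{\lambda/2}+P_\lambda+P_{2\lambda})\Pi$. Then $\zeta Z'=Q(\zeta Z')+[\zeta,Q]Z'$. The first term is bounded by (5.4). For the second, (2.1) and Bernstein's inequality give
$$
\|[\zeta,Q]Z'\|_{L^2L^\infty}\lesssim\ell^{1/2}(\lambda\ell)^{-1}\lambda^{3/2}\|Z\|_X\le\lambda\|Z\|_X .
$$
Finally, $\zeta\gtrsim1$ on $B(x_0,\ell)$. ∎

## 6. The global Strichartz estimate and the proof of Theorem 1

**Proposition 6.1.** *Assume (A) with $3/2<\sigma<2$, and let $\delta$ be as in Section 5. For large $\lambda$,*
$$
\|P_\lambda\Pi Z\|_{L^2([0,T];L^\infty)}\lesssim\lambda^{s_*(\sigma)-1+\delta}\|Z\|_{X([0,T])} .
$$

*Proof.* Normalize $\|Z\|_X=1$ and replace $Z$ by $\tilde P_\lambda\Pi Z$. By Lemma 4.1 we then have $\|Z\|_X+\|Z\|_{LE}\lesssim1$.

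Choose $\tau$ with $\tau^{\sigma+2}=\lambda^{\sigma-2-\delta}$. Then $\lambda^{-1/5}\le\tau\le\lambda^{-\delta}$. For $j\in\mathbb Z^3$ put
$$
\gamma_j(t)=\Phi_t(\tau j),\qquad\mathcal T_j=\{(t,x):|x-\gamma_j(t)|\le4\tau\},\qquad\mathfrak m_j=\int_{B(\tau j,20\tau)}G^2 .
$$
The tubes $\mathcal T_j$ have bounded overlap, and the concentric tubes of radius $3\tau$ cover $[0,T]\times\mathbb R^3$. Also $\sum_j\mathfrak m_j\lesssim1$.

Let $R_j$ be the largest power of $2$ not exceeding $\tau/(1+\mathfrak m_j/\tau)$, and let $\ell_j=\lambda^{-\delta}R_j$. Then
$$
\tau^2\lesssim R_j\le\tau,\qquad R_j^{\sigma+1}\mathfrak m_j\le\tau^{\sigma+2},\qquad\ell_j^{-1}\approx\lambda^\delta(\tau^{-1}+\mathfrak m_j\tau^{-2}).
$$
For each $j$, consider the cylinders
$$
Q=I\times B(x_0,\ell_j),\qquad I=[n\ell_j,(n+1)\ell_j]\cap[0,T],\quad x_0\in\ell_j\mathbb Z^3,
$$
that meet the tube of radius $3\tau$ about $\gamma_j$. Their enlargements $Q^*=I\times B(x_0,4\ell_j)$ lie in $\mathcal T_j$. So the family of all $Q^*$, over all $j$, has bounded overlap. For $t_0=\min I$ we have $\Phi_{t_0}^{-1}B(x_0,2R_j)\subset B(\tau j,20\tau)$. Thus Proposition 5.1 applies to every $Q$.

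Let $\chi_Q=\chi((x-x_0)/2\ell_j)$. On $Q$, decay of the kernel gives
$$
|P_\lambda\Pi((1-\chi_Q)Z)|\lesssim\lambda^{3/2}(\lambda\ell_j)^{-10}\lesssim1 .
$$
Bounding the supremum over cylinders by the sum, we get
$$
\|P_\lambda\Pi Z\|_{L^2L^\infty}^2\lesssim1+\lambda^{2+2\kappa}\sum_Q\|\chi_QZ\|_{X(I)}^2 .
$$
By (2.2),
$$
\|\chi_QZ\|_{X(I)}^2\lesssim\ell_j^{-1}\|Z\|_{L^2(Q^*)}^2+\|\mathbf 1_{Q^*}\mathcal LZ\|_{L^1L^2}^2+\mathbf 1_{T\in I}\|\chi_QZ(T)\|_2^2 .
$$
The last term accounts for the final interval, which may be short. The last two terms sum to $O(1)$, by bounded overlap and Minkowski's inequality.

For the first term we use both $\sum_j\|Z\|^2_{L^2(\mathcal T_j)}\lesssim1$ and the local energy bound $\|Z\|^2_{L^2(\mathcal T_j)}\lesssim\tau$. They give
$$
\sum_j\ell_j^{-1}\|Z\|_{L^2(\mathcal T_j)}^2\lesssim\lambda^\delta\Big(\tau^{-1}+\sum_j\mathfrak m_j\tau^{-2}\cdot\tau\Big)\lesssim\lambda^\delta\tau^{-1}.
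$$
Hence $\|P_\lambda\Pi Z\|_{L^2L^\infty}\lesssim\lambda^{1+\kappa+\delta/2}\tau^{-1/2}\le\lambda^{s_*(\sigma)-1+\delta}$. ∎

**Proof of Theorem 1.** Choose $\sigma_1\in(3/2,2)$ with $\sigma_1\le\sigma$ and $s>s_*(\sigma_1)$. Apply Proposition 6.1 with $\sigma_1$ and with $\delta<s-s_*(\sigma_1)$. Let $K'\subset J$ be a compact interval containing $K$ in its interior.

First let $U_0\in H^\infty$. The smooth solution continues as long as $\nabla U\in L^1L^\infty$ and $U$ stays in a compact subset of $J\times\mathbb R^3$ [M]. Suppose (A) holds on $[0,T]$. Bernstein's inequality gives
$$
\|\nabla P_{\le\Lambda}U\|_\infty\lesssim\Lambda^{1/2},\qquad\|\nabla P_\lambda(1-\Pi)U\|_\infty\lesssim\lambda^{3/2-\sigma}.
$$
Proposition 6.1 with $Z=\tilde P_\lambda U$, together with (3.1), then gives for large $\Lambda$
$$
\|\nabla U\|_{L^2L^\infty}\le C\big(T^{1/2}\Lambda^{1/2}+\Lambda^{s_*(\sigma_1)+\delta-s}\big).
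$$
Also $\|U(t)-U_0\|_\infty\le CT^{1/2}$. Choosing $\Lambda$ large and then $T$ small strictly improves the last two conditions in (A). By continuity, the solution exists and satisfies (A) and (3.1) up to a time depending only on $M,K,s,\sigma$.

For general data, apply this to $P_{\le N}U_0$ with $N$ large and $K$ slightly enlarged. The solutions form a Cauchy sequence in $C([0,T];L^2)$ by Lemma 2.2.

Every precompact subset of $\mathcal H^{s,\sigma}$ is bounded in the weighted norm of (3.1) for some admissible $\beta$ with $\beta_\nu\to\infty$. So the high-frequency tails of these solutions are uniformly small in $L^\infty\mathcal H^{s,\sigma}$. The sequence therefore converges in $C([0,T];\mathcal H^{s,\sigma})$, to a solution satisfying (3.1) and $\|\nabla U\|_{L^2L^\infty}\le1$.

The same argument, applied to a convergent sequence of data, proves continuous dependence. Uniqueness follows from Lemma 2.2. ∎

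## 7. Proof of Theorem 2

Notation introduced in this section is independent of Sections 3–6. Rescaling $t,h,v$, we assume $c(0)=1$. The hypothesis on the pressure says that
$$
\Gamma:=1+c'(0)=1+\frac{\bar\rho p''(\bar\rho)}{2p'(\bar\rho)}\ne0 .
$$
The hypotheses on the exponents imply $\sigma<2$ and $s<29/14$. Fix a compact neighbourhood $\mathcal K$ of $0$ in $J\times\mathbb R^3$. Let $C_0$ be the constant of Lemma 2.2, and put $C_1=C_0+5$.

**Proposition 7.1.** *For all $L\in(0,1)$ and $N\ge1$ there is $U_0\in C_c^\infty(B(0,5L))$ with $\|U_0\|_{\mathcal H^{s,\sigma}}\le2/N$ and the following property. Every $H^s$ solution on $[0,L]$ that takes values in $\mathcal K$, and whose datum equals $U_0$ on $B(0,C_1L)$, satisfies $\|h(L)\|_{H^s}\ge N$.*

**Deduction of Theorem 2.** For $n\ge n_0$, take the datum with $L=2^{-n}$ and $N=2^n$, and translate it to $x_n=10C_12^{-n}e_1$. The balls $B(x_n,C_12^{-n})$ are disjoint. The sum of these data is compactly supported, smooth away from $0$, and has norm at most $2^{2-n_0}$.

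Take $n_0$ large, and suppose there is an $H^s$ solution. It is continuous in $L^\infty$, so it takes values in $\mathcal K$ for small times. Then $\|h(2^{-n})\|_{H^s}\ge2^n$ for all large $n$, a contradiction. ∎

We now prove Proposition 7.1. In Steps 1–3 we choose functions of $(\theta,y)\in\mathbb R\times\mathbb R^2$ and a periodic coefficient $q$. Only afterwards does the wavelength $\varepsilon$ tend to zero.

### Step 1. A Burgers profile

Take $f\in C_c^\infty(\mathbb R)$ with $\min f'=-1$, and let $0<b_*<1$. The problem
$$
\partial_bw^0+w^0\partial_\theta w^0=0,\qquad w^0(0)=b_*f(\theta)\chi(y)
$$
has a smooth, compactly supported solution for $0\le b\le1$. For $|y|\le1$ we have $\sup_\theta|\partial_\theta w^0(1)|\ge b_*/(1-b_*)$, while the $L^2_\theta$ norm is conserved. By the one-dimensional Sobolev inequality, $\||D_\theta|^sw^0(1)\|_2\to\infty$ as $b_*\to1$. Fix $b_*$ such that
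$$
\||D_\theta|^sw^0(1)\|_2>3N^2\mathcal N,\qquad\text{where }\mathcal N=\||D_\theta|^sw^0(0)\|_2 .
$$
The set $|D_\theta|^{-s}\partial_\theta^3C_c^\infty$ is dense in $L^2$. So there is a real $g\in C_c^\infty$ with
$$
\||D_\theta|^{-s}g\|_2\le1,\qquad\langle w^0(1),g\rangle>3N^2\mathcal N .
$$
Put $H=1+\sup_b\|\partial_\theta w^0\|_\infty$, and choose $\delta_0>0$ with
$$
C_0e^{2C_0H/|\Gamma|}\,\delta_0\,\|g\|_2\le N^2\mathcal N. \tag{7.1}
$$

Let $w=\psi(D_\theta)w^0$, where $\psi\in C_c^\infty(\mathbb R\setminus\{0\})$ is even and $0\le\psi\le1$. As $\psi$ increases to $1$, we have $w\to w^0$ in $C^1([0,1];H^3)$. Fix $\psi$ such that
$$
\sup_b\|\partial_bw+w\partial_\theta w\|_2<\delta_0,\qquad\sup_b\|\partial_\theta w\|_\infty<H,\qquad\langle w(1),g\rangle>3N^2\mathcal N. \tag{7.2}
$$
Let $\mathcal S_0$ be the space of real Schwartz functions whose $\theta$-frequency $k$ lies in $\operatorname{supp}\psi$. Then $w\in C^\infty([0,1];\mathcal S_0)$, and $\partial_\theta^{-1}$ acts continuously on $\mathcal S_0$.

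### Step 2. The harmonic oscillator

Let $\mathcal U(\phi)$ be the unitary group on $L^2(\mathbb R^3)$ that acts at $\theta$-frequency $k$ as
$$
\exp\Big(-\frac{i\phi}2\big(-k^{-1}\Delta_y+k|y|^2\big)\Big).
$$
The dilation $y\mapsto|k|^{1/2}y$ turns $\frac12(-k^{-1}\Delta_y+k|y|^2)$ into $\operatorname{sgn}k$ times the standard two-dimensional oscillator, whose eigenvalues are $1,2,3,\dots$. So $\mathcal U$ is $2\pi$-periodic and acts smoothly on $\mathcal S_0$. Define the continuous periodic functions
$$
\mathsf E(\phi)=\sup_b\big\|\mathcal U(\phi)\partial_bw+(\mathcal U(\phi)w)\,\partial_\theta\mathcal U(\phi)w\big\|_2,\qquad\mathsf H(\phi)=\sup_b\|\partial_\theta\mathcal U(\phi)w\|_\infty .
$$
By (7.2), $\mathsf E(0)<\delta_0$ and $\mathsf H(0)<H$.

Let $A(\phi)=e^{j(\cos\phi-1)}$ and $A_1=\int_0^{2\pi}A$. As $j\to\infty$, the measure $A\,d\phi/A_1$ concentrates at $\phi=0$ modulo $2\pi$. Fix $j$ such that
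$$
\frac1{A_1}\int_0^{2\pi}\mathsf EA\,d\phi<\delta_0,\qquad\frac1{A_1}\int_0^{2\pi}\mathsf HA\,d\phi<H. \tag{7.3}
$$

### Step 3. A periodic system of lenses

Define $\phi(\tau)$ by $\tau=\int_0^{\phi(\tau)}A^2$. Put
$$
\tau_0=\int_0^{2\pi}A^2,\qquad a(\tau)=A(\phi(\tau)),\qquad q=a^{-4}-a''/a .
$$
Then $a$ and $q$ are smooth and $\tau_0$-periodic, $\phi'=a^{-2}$, $a(0)=1$ and $a'(0)=0$. Set
$$
Q=\tfrac12q(\tau)|y|^2,\qquad\mathcal P=\partial_\tau+Q\partial_\theta+\tfrac12\Delta_y\partial_\theta^{-1},
$$
$$
(\mathcal M(\tau)F)(\theta,y)=a^{-1}F\Big(\theta+\frac{a'}{2a}|y|^2,\ \frac ya\Big).
$$
The operator $\mathcal M(\tau)$ is unitary on $L^2$, preserves $\mathcal S_0$, and commutes with $\partial_\theta$. The classical lens transform (see [C]) states that
$$
\mathcal P\big[\mathcal M(\tau)\mathcal U(\phi(\tau))F\big]=0\qquad(F\in\mathcal S_0). \tag{7.4}
$$
To verify it, note that at frequency $k$ the equation $\mathcal Pu=0$ is $i\partial_\tau\hat u=-\frac1{2k}\Delta_y\hat u+\frac k2q|y|^2\hat u$. Substituting $\hat u=a^{-1}e^{ika'|y|^2/2a}\hat F(\phi,Y)$ with $Y=y/a$ gives
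$$
i\partial_\phi\hat F=-\frac1{2k}\Delta_Y\hat F+\frac k2\,a^4\Big(q+\frac{a''}a\Big)|Y|^2\hat F .
$$
By the choice of $q$, this is the equation defining $\mathcal U$.

### Step 4. Scales and the pulse profile

Put $B=\tau_0/(LA_1)$, and define $r_0$ by $Br_0\mathcal N/|\Gamma|=1/N$. Fix $\delta>0$ smaller than both $1/100$ and $2-(s-\frac32)(\sigma+2)$. For small $\varepsilon>0$ let
$$
r=r_0\varepsilon^{s-3/2},\qquad\alpha=\varepsilon/r,\qquad\Omega=\varepsilon/r^2,\qquad\Lambda=\varepsilon^{-\delta}.
$$
From now on, implicit constants may depend on everything except $\varepsilon$. We have $\alpha=r\Omega$ and $\alpha^2=\varepsilon\Omega$. Since $2<s<29/14$, we also have $\Omega\to\infty$ and $\Omega\lesssim\varepsilon^{-1/7}$. Hence
$$
\alpha\Omega\Lambda^3\to0,\qquad\varepsilon^{1/2}\Omega^3\Lambda^5\to0,\qquad\varepsilon^2r^{-2-\sigma}\Lambda\to0. \tag{7.5}
$$
We let $\varepsilon\to0$ along the sequence for which $n=\Omega L/\tau_0$ is an integer.

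For $0\le t\le L$ put
$$
\tau=\Omega t,\qquad b=\frac B\Omega\int_0^\tau a^{-1},\qquad u=\frac B\Gamma\,\mathcal M(\tau)\,\mathcal U(\phi(\tau))\,w(b).
$$
Then $\dot b=db/dt=B/a$, and $\dot b\,dt=A\,d\phi/(nA_1)$. So $b$ runs from $0$ to $1$, and
$$
u|_{t=0}=\frac B\Gamma w(0),\qquad u|_{t=L}=\frac B\Gamma w(1). \tag{7.6}
$$
The functions $u$ and $\partial_\tau u$ stay in a bounded subset of $\mathcal S_0$, uniformly in $\varepsilon$. By (7.4),
$$
\Omega\mathcal Pu+\Gamma u\partial_\theta u=\frac B\Gamma\,\dot b\,\mathcal M\big[\mathcal U\partial_bw+(\mathcal Uw)\partial_\theta\mathcal Uw\big].
$$
Also $\|\partial_\theta u\|_\infty\le\dot b\,\mathsf H(\phi)/|\Gamma|$. Therefore (7.3) gives
$$
\int_0^L\|\Omega\mathcal Pu+\Gamma u\partial_\theta u\|_{L^2_{\theta,y}}dt\le\frac{B\delta_0}{|\Gamma|},\qquad\int_0^L\|\partial_\theta u\|_\infty\,dt\le\frac H{|\Gamma|}. \tag{7.7}
$$

### Step 5. The jet

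In physical variables, set $y=(x_1,x_2)/r$ and $\theta=(x_3-t)/\varepsilon$. Define the time-independent, divergence-free field
$$
\eta=(-\partial_3\Psi,0,\partial_1\Psi),\qquad\Psi=\alpha^2r\,q(\Omega x_3)\,\chi\Big(\frac{x_3}{2L}\Big)\chi\Big(\frac y\Lambda\Big)\Big(\frac{y_1^3}6+\frac{y_1y_2^2}2\Big).
$$
For $|y|\le\Lambda$ and $|x_3|\le2L$ we have $\eta_3=\frac12\alpha^2q(\Omega x_3)|y|^2$. The support of $\eta$ lies in $B(0,5L)$ and has volume $O(r^2\Lambda^2)$.

We have $|\Psi|\lesssim\alpha^2r\Lambda^3$. Each derivative in $x_1$ or $x_2$ costs a factor $(r\Lambda)^{-1}$, and each derivative in $x_3$ costs $\Omega\le(r\Lambda)^{-1}$. Thus
$$
|\eta|\lesssim\alpha^2\Lambda^2,\qquad|\eta_1|\lesssim\alpha^3\Lambda^3,\qquad|\nabla\eta|\lesssim\alpha\Omega\Lambda,\qquad|\eta\cdot\nabla\eta|\lesssim\alpha^4\Lambda^4\Omega .
$$
By interpolation and (7.5),
$$
\|\eta\|_{H^{\sigma+1}}\lesssim\varepsilon^2r^{-2-\sigma}\Lambda^{2-\sigma}\to0,\qquad\|\eta\cdot\nabla\eta\|_2\lesssim\varepsilon^2\Omega^3\Lambda^5r=o(\varepsilon^{3/2}r). \tag{7.8}
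$$

### Step 6. An approximate solution

Define
$$
\hat U=(0,\eta)+Z,\qquad Z=(Z^0,\mathbf Z)=\varepsilon\Big(u+\tfrac12\alpha^2\Delta_y\partial_\theta^{-2}u,\ \ \alpha\nabla_y\partial_\theta^{-1}u,\ \ u\Big).
$$
The field $\mathbf Z=\nabla_x(\varepsilon^2\partial_\theta^{-1}u)$ is curl free. Since $\operatorname{div}\eta=0$,
$$
\begin{aligned}
\mathcal L_{\hat U}\hat U={}&\big(\partial_t+\alpha^2Q\partial_3+S(\nabla)\big)Z+\big(\mathbf Z\cdot\nabla+(c(Z^0)-1)S(\nabla)\big)Z\\
&+(\eta_3-\alpha^2Q)\partial_3Z+\eta_1\partial_1Z+(0,\mathbf Z\cdot\nabla\eta)+(0,\eta\cdot\nabla\eta).
\end{aligned}
$$
The last term is controlled by (7.8). We estimate the others in $L^2_{\theta,y}$, uniformly for $0\le t\le L$. Put $\mathbf e=(1,0,0,1)$, and note that
$$
\varepsilon\partial_t=-\partial_\theta+\alpha^2\partial_\tau,\qquad\varepsilon\partial_3=\partial_\theta,\qquad\varepsilon(\partial_1,\partial_2)=\alpha\nabla_y .
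$$

- In the first term, the contributions of orders $1$ and $\alpha$ cancel. What remains is $\alpha^2(\mathcal Pu)\mathbf e+O(\alpha^3)$. Here $\alpha^2=\varepsilon\Omega$ and $\alpha^3=\varepsilon\alpha\Omega=o(\varepsilon)$.
- Since $S(e_3)\mathbf e=\mathbf e$, the second term is $\varepsilon\Gamma(u\partial_\theta u)\mathbf e+O(\varepsilon\alpha+\varepsilon^2)$.
- We have $\Omega x_3=\tau+\alpha^2\theta$. So $|\eta_3-\alpha^2Q|\lesssim\alpha^4|\theta||y|^2$ where $|y|\le\Lambda$ and $|x_3|\le2L$. Elsewhere $|y|>\Lambda$ or $|\theta|>L/\varepsilon$, and the Schwartz decay of $u$ gives every power of $\varepsilon$. The third term is therefore $o(\varepsilon)$.
- The fourth and fifth terms are $O(\alpha^4\Lambda^3)$ and $O(\varepsilon\alpha\Omega\Lambda)$. Both are $o(\varepsilon)$ by (7.5).

Since $\|\cdot\|_{L^2_x}=\varepsilon^{1/2}r\|\cdot\|_{L^2_{\theta,y}}$, it follows from (7.7) and (7.8) that, for small $\varepsilon$,
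$$
\|\mathcal L_{\hat U}\hat U\|_{L^1L^2}\le\varepsilon^{3/2}r\Big(\frac{B\delta_0}{|\Gamma|}+o(1)\Big),\qquad\|\nabla\hat U\|_{L^1L^\infty}\le\frac{2H}{|\Gamma|}. \tag{7.9}
$$
Moreover $\|\hat U\|_\infty\to0$, so $\hat U$ takes values in $\mathcal K$.

### Step 7. Conclusion

Set $U_0=(0,\eta)+\chi(x/L)Z(0)\in C_c^\infty(B(0,5L))$. It differs from $\hat U(0)$ by less than any power of $\varepsilon$, in every $H^k$. By Plancherel's theorem and (7.6),
$$
\|Z(0)\|_{H^s}\to\sqrt2\,\frac{Br_0}{|\Gamma|}\||D_\theta|^sw(0)\|_2\le\frac{\sqrt2}N .
$$
Since $\mathbf Z$ is curl free and $s<\sigma+1$, (7.8) gives $\|U_0\|_{\mathcal H^{s,\sigma}}\le2/N$ for small $\varepsilon$.

Let $U$ be any solution as in the proposition. By Lemma 2.2, (7.9) and (7.1),
$$
\|g\|_2\,\|(U-\hat U)(L)\|_{L^2(B(0,2L))}\le\varepsilon^{3/2}r\,\frac B{|\Gamma|}\big(N^2\mathcal N+o(1)\big),
$$
where the $o(1)$ does not depend on $U$.

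The function $g_\varepsilon(x)=g((x_3-L)/\varepsilon,y)$ is supported in $B(0,2L)$ and has $L^2$ norm $\varepsilon^{1/2}r\|g\|_2$. Hence (7.2) and (7.6) give
$$
\Big|\int h(L)\,g_\varepsilon\,dx\Big|\ge\varepsilon^2r^2\frac B{|\Gamma|}\big(3N^2\mathcal N-N^2\mathcal N-o(1)\big)\ge\varepsilon^2r^2\frac B{|\Gamma|}N^2\mathcal N .
$$
On the other hand,
$$
\Big|\int h(L)\,g_\varepsilon\,dx\Big|\le\|h(L)\|_{H^s}\,\||D_3|^{-s}g_\varepsilon\|_2\le\varepsilon^{s+1/2}r\,\|h(L)\|_{H^s}.
$$
Since $\varepsilon^{3/2-s}r=r_0$, we conclude that $\|h(L)\|_{H^s}\ge Br_0N^2\mathcal N/|\Gamma|=N$. This proves Proposition 7.1, and with it Theorem 2. ∎
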